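\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\vec H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}_\infty}
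\newcommand{\cur}[1]{[\![#1]\!]}

\title[Regularity at infinity with arbitrary multiplicity]{Regularity at Infinity for Area-Minimizing Currents of Arbitrary Codimension and Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be an area-minimizing integral $n$-current in $\Hyp^{n+k}$ whose limit set lies in a $C^{1,1}$ submanifold $\Gamma$ of dimension $n-1$. We prove that, near every point of $\Gamma$ outside a closed set of Hausdorff dimension at most $n-3$, the current is a finite sum of disjoint smooth minimal sheets with boundary $\Gamma$. Nothing is assumed about codimension, multiplicity or mass growth. For $n=2$ the exceptional set is empty, so complete area-minimizing surfaces with such boundaries have finite topology and finitely many singular points. For all $n\ge3$ and $k\ge2$, a local example shows that the bound $n-3$ is attained.
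\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Fix $n\ge2$ and $k\ge1$. We realize $\Hyp=\Hyp^{n+k}$ as the set of points $P=(x,z,y)\in\R^{n-1}\times\R^k\times(0,\infty)$ with the metric $y^{-2}|dP|^2$. Anderson \cite{An} showed that a closed oriented $(n-1)$-dimensional submanifold $\Gamma$ at infinity bounds a complete area-minimizing integral current. For $k=1$, Hardt and Lin \cite{HL} described all such currents: if $\Gamma$ is $C^{1,\alpha}$, the support is, near $\Gamma$, a finite union of $C^{1,\alpha}$ hypersurfaces with boundary $\Gamma$. Regularity of this kind is the starting point for asymptotic expansions \cite{Lin2,HJ} and for the study of renormalized area \cite{AM}.

For $k\ge2$ the sheets of a minimizer cannot be ordered, and they may branch. Lin \cite{Lin1} proved regularity at infinity for minimizers modulo $2$ and posed several questions about integral currents. Jiang and Xie \cite{JX1} proved regularity for integral currents which have multiplicity one at infinity and satisfy a mass-growth condition. In \cite{JX2} they removed the growth condition, using the doubling theorem of Colding and Minicozzi \cite{CM}. Their mass bound holds for every multiplicity. Their regularity theorem still requires multiplicity one, because of the possibility of branching. This leaves the following question.

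\begin{problem}\label{prob}
Does the theorem of Hardt and Lin hold for all area-minimizing currents in higher codimension? Can branching or topology accumulate at infinity?
\end{problem}

\subsection{Statement of the results}

Let $O\subset\R^{n+k}$ be open, and let $\Gamma$ be a relatively closed $(n-1)$-dimensional $C^{1,1}$ submanifold of $O\cap\{y=0\}$. Let $T$ be a locally area-minimizing, locally integral $n$-current in $O\cap\Hyp$ such that
\begin{equation}\label{hyp}
 \partial T=0,\qquad \overline{\supp T}\cap O\cap\{y=0\}\subset\Gamma .
\end{equation}
Call $q\in\Gamma$ \emph{regular} if, in a Euclidean neighborhood of $q$, the current is a finite (possibly empty) sum $\sum_iQ_i\cur{M_i}$ of the following kind. The $Q_i$ are integers, the $M_i$ are pairwise disjoint smooth minimal submanifolds of $\Hyp$, and each $M_i\cup\Gamma$ is a $C^{1,1}$ submanifold with boundary $\Gamma$, orthogonal to $\{y=0\}$. The remaining points of $\Gamma$ form a relatively closed set $\Sing T$.

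\begin{theorem}\label{thm:main}
Under these hypotheses, $\Sing T$ is empty if $n=2$, and has Hausdorff dimension at most $n-3$ if $n\ge3$. Moreover, near every point of $\Gamma$, regular or not, $\supp T$ lies within Euclidean distance $Cy^{n+1}$ of a single $C^{1,1}$ submanifold with boundary $\Gamma$.
\end{theorem}

For surfaces this gives a complete global description.

\begin{theorem}\label{thm:surfaces}
Let $T$ be a locally area-minimizing integral $2$-current without boundary in $\Hyp^{2+k}$. Suppose that its limit set in the sphere at infinity lies in a finite disjoint union of $C^{1,1}$ Jordan curves. Then, outside a compact set, $\supp T$ is a finite disjoint union of smooth embedded annuli. The current has finitely many singular points, and it is a finite sum of branched minimal immersions of surfaces of finite topological type.
\end{theorem}

In higher dimensions the conclusion of Hardt and Lin fails, and Theorem~\ref{thm:main} gives the exact size of the failure.

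\begin{theorem}\label{thm:example}
Let $n\ge3$ and $k\ge2$. Let $O$ be the unit ball and $\Gamma=O\cap\{z=0,\ y=0\}$. There is a locally area-minimizing integral current $T$ in $O\cap\Hyp$ which satisfies \eqref{hyp}, has multiplicity two along $\Gamma$, and has $\cH^{n-3}(\Sing T)>0$.
\end{theorem}

These theorems answer Problem~\ref{prob} for $C^{1,1}$ boundaries. We do not treat $C^{1,\alpha}$ boundaries with $\alpha<1$, and the example is local, like Theorem~\ref{thm:main} itself.

The proof has three parts. First, we construct a center manifold $M$ that extends to infinity, and show that the sheets of $T$ approach it like $y^{n+1}$. Second, a frequency function built from the Killing field of dilations shows that the sheets cannot have contact of infinite order at a point of $\Gamma$ unless they coincide. Third, the displacement from $M$, divided by $y^{n+1}$ and normalized, converges \emph{uniformly up to $\Gamma$} to an axially symmetric multivalued Dirichlet minimizer in $\R^{2n+2}$. The current splits wherever this limit has distinct values on the axis. The other points of the axis form a set of codimension at least two in it.

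\begin{remark}
The closest earlier results concern Euclidean boundaries of higher multiplicity. De Lellis, Nardulli and Steinbr\"uchel \cite{DNS} proved regularity at one-sided points for $n=2$. Fleschler and Resende \cite{FR} proved that the one-sided singular set is $(n-3)$-rectifiable, and Fleschler showed that it can be nonempty; see \cite{Fl}. There, distinct sheets at a regular point are transversal. Here the area integrand is singular along $\Gamma$ and all sheets are tangent to high order, so those theorems do not apply.

The combination of a center manifold with a frequency function is due to Almgren \cite{Alm}, and we use many ideas from its treatment by De Lellis and Spadaro \cite{DS0,DS1,DS2}. Comparison with classical minimal graphs at a high polynomial rate comes from Brena, De Lellis and Franceschini \cite{BDF}. Frequency functions defined directly on the current appear in \cite{KW}, and interior unique continuation is studied in \cite{BD}. Lemma~\ref{lem:blow} is a curved version of the harmonic approximation of \cite{DS1} and the height bound of \cite{DMS}.
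\end{remark}

Section~\ref{sec:pre} collects notation and known results. Section~\ref{sec:tech} contains the estimates. Theorems~\ref{thm:main} and~\ref{thm:surfaces} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:example} in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}

\subsection{Hyperbolic-space conventions}

Write $\xi=\pi(P)=(x,y)$ and $\cD_R=\{|\xi|<R,\ y>0\}$. A point lies \emph{over} a set if its image under $\pi$ belongs to that set. We write $B(\xi,\rho)$ for balls of the metric $y^{-2}|d\xi|^2$, and $B_\rho$ for Euclidean balls. The symbol $D$ denotes Euclidean derivatives, $\nabla$ hyperbolic ones, and $|P|$ the Euclidean norm. For an $n$-plane $S$, $\nabla^Sh$ is the projection of $\nabla h$ to $S$, and $\Delta_Sh$ is the trace of $\nabla^2h$ on $S$. We write $\lesssim$ for inequality up to a constant, and $\approx$ for inequality in both directions.

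For $q\in\{y=0\}$, each of the functions $F=1/y$, $z_\alpha/y$ and $(|P-q|^2-\rho^2)/y$ satisfies $\nabla^2F=Fg_\Hyp$. Put $t=\log|P-q|$. It follows that $|\nabla t|=y/|P-q|$ and
\begin{equation}\label{hess}
 \Delta_Sy^s=y^s\bigl(s(s+1)|\nabla^S\log y|^2-sn\bigr),\qquad
 \nabla^2t=-2\,dt\odot d\log\frac{|P-q|}{y},
\end{equation}
where $\odot$ is the symmetrized product.

\subsection{Currents and multivalued functions}

We use \cite{Si} for currents and \cite{DS0} for $Q$-valued functions. The following facts are known.

\smallskip
\noindent(F1) If $h$ is $C^2$ and $h|_{\supp T}$ has a local maximum at a point near which $T$ is stationary, then at that point there is an $n$-plane $S$ with $\nabla^Sh=0$ and $\Delta_Sh\le0$. The inequality is in \cite{Wh}. For the tangency, normalize the maximum to be $0$, apply the inequality to $h+Kh^2$, and let $K\to\infty$.

\smallskip
\noindent(F2) A $Q$-valued Dirichlet minimizer $u$ in $\R^m$ is locally H\"older continuous, and $\int_{B_\rho}|Du|^2\lesssim\rho^{m-2+2\alpha}\int_{B_1}|Du|^2$ for some $\alpha=\alpha(m,Q)\in(0,1)$. Off a closed set of dimension at most $m-2$, it is locally a sum of harmonic sheets, any two of which are identical or disjoint. Subtracting its average preserves minimality. If $u\not\equiv Q\cur0$, its tangent functions at a point where $u=Q\cur0$ are nonzero minimizers, homogeneous of positive degree \cite[Chapter~3]{DS0}. Consequently, bounded entire minimizers are constant, and two minimizers on a connected open set that agree on an open subset agree everywhere.

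\smallskip
\noindent(F3) There are a bi-Lipschitz embedding $\iota$ of the space of $Q$-points into a Euclidean space, with $|D(\iota\circ u)|=|Du|$, and a Lipschitz left inverse $\varrho$ of $\iota$ defined on the whole Euclidean space \cite[Chapter~2]{DS0}.

\subsection{Localization near the asymptotic boundary}

We call $T$ \emph{$\delta$-normalized of degree $Q\ge1$} if the following hold. It is area minimizing and without boundary in $\pi^{-1}\cD_{100}$, and $\pi_\#T=Q\cur{\cD_{100}}$. Its mass in hyperbolic unit balls centered over $\cD_{30}$ is at most $C(n)Q$. Finally, $\Gamma$ is the graph of a function $f_\Gamma(x)$ with
\[
 f_\Gamma(0)=0,\quad Df_\Gamma(0)=0,\quad |D^2f_\Gamma|\le\delta,\qquad
 |z-f_\Gamma(x)|\le\delta y^2\ \text{ on }\supp T .
\]

We use the mass bound \cite[Theorem~1.5]{JX2}. Suppose that, in a hyperbolic ball of radius $2$, a minimizer has no boundary, and that both its support and the center of the ball lie within $\delta_*(n)$ of a vertical $n$-plane. Suppose also that its Euclidean projection onto that plane has degree $Q$ over the corresponding disk of radius $3/2$. Then its mass in the concentric unit ball is at most $C(n)|Q|$. The statement in \cite{JX2} has $Q\ge1$; its proof applies verbatim to $Q=0$.

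\begin{lemma}\label{lem:loc}
Assume \eqref{hyp} and let $q\in\Gamma$. Either $T$ vanishes near $q$, or there is $Q\ge1$ with the following property. For every $\delta>0$, the restriction of $\pm T$ to a neighborhood of $q$ becomes $\delta$-normalized of degree $Q$ after a similarity of $\Hyp$ taking $q$ to $0$.
\end{lemma}

\begin{proof}
Let $c\in\{y=0\}$, and suppose that $\overline{B_\rho(c)}\subset O$ misses $\Gamma$. By (F1), the function $(\rho^2-|P-c|^2)/y$ has no positive maximum on $\supp T$. Hence $\supp T$ misses $B_\rho(c)$. Near $q$, the manifold $\Gamma$ can be touched in every normal direction by balls of a fixed radius whose interiors miss it. Therefore $|z-f_\Gamma(x)|\le Cy^2$ on $\supp T$ near $q$, and a dilation makes the constants small.

Restrict $T$ to $\{|z|<1\}$ over a large half-ball. The restriction is minimizing in the full cylinder, because retractions in the variable $z$ do not increase mass. It has a degree by the constancy theorem. Now apply the mass bound, using the vertical planes tangent to $\Gamma$.
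\end{proof}

\subsection{Tubular neighborhoods}\label{sec:tube}

Let $M\subset\Hyp$ be an oriented $n$-dimensional submanifold with bounded second fundamental form $A$ and mean curvature vector $\bH$. Near $M$, let $p$ be the nearest-point projection and $d$ the distance to $M$, and write $P=\exp_p\nu$. The quantities $A$ and $\bH$ are always evaluated at $p$.

The fibers of $p$ are totally geodesic; we call them vertical. Their orthogonal complements form the horizontal distribution of the normal connection. In the hyperboloid model, the horizontal lift of $U\in T_pM$ is $\mathcal BU$, where
\[
 \mathcal B=\cosh d-\frac{\sinh d}{d}A_\nu,\qquad J=\det\mathcal B,\qquad
 \log J=-\langle\bH,\nu\rangle+\tfrac12\bigl(nd^2-|A_\nu|^2\bigr)+O(d^3).
\]
For an oriented $n$-plane $S$ at $P$, let $e$ be the squared distance between the unit $n$-vectors of $S$ and of the horizontal plane. Let $\beta$ be the trace on $S$ of the vertical projection. In terms of principal angles one sees that
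\[
 |\nabla^Sd|^2\le\beta\lesssim e,\qquad|\beta-e|\lesssim e^2 .
\]
Put $\Lambda=1-p^*\mathrm{vol}_M(S)=1-(1-e/2)/J$. The Hessian of $d^2/2$ has vertical block $I+O(d^2)$, horizontal block $d\,\mathcal B^{-1}\partial_d\mathcal B$, and no mixed block. Hence
\begin{align}
 \Delta_S(d^2/2)&=(1+O(d))\beta+nd^2-|A_\nu|^2-\langle\bH,\nu\rangle+O(d^3),\label{lapd}\\
 2\Lambda&=e+nd^2-|A_\nu|^2+O(de+d^3+|\bH|d).\label{Lam}
\end{align}

\section{Technical Lemmas}\label{sec:tech}

\subsection{Interior estimates relative to a graph}

After magnification of a region of $\Hyp$, the metric is a multiple of $a^{-2}|dP|^2$, with $a$ an affine function of $y$. A \emph{pair} $(T,f)$ over a bounded convex open set $\Omega\subset\R^n$ consists of the following data.
\begin{itemize}
\item An affine function $a(y)$ with $c_0\le a\le c_0^{-1}$ and $|a'|\le c_0^{-1}$.
\item An integral current $T$ of bounded support, without boundary in $\Omega\times\R^k$ and minimizing there for $a^{-2}|dP|^2$. We require $\pi_\#T=Q\cur\Omega$ and $\|T\|(B_\rho(P))\le C_0\rho^n$ for $\rho\le c_0$.
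\item A function $f\in C^3(\Omega,\R^k)$ with $|D^2f|\le1$ and $|Df|+|m|\le\delta_0$.
\end{itemize}
Here $m=\Div(a^{-n}D\mathcal A(Df))$, where $\mathcal A(L)=\det(I+L^{\mathsf T}L)^{1/2}$. Thus $|m|$ is comparable to the mean curvature of the graph of $f$. Constants, including the small constant $\delta_0$, depend on $n,k,Q,c_0,C_0$ and the domains. For magnifications of a normalized current, the mass bounds follow from monotonicity.

Let $\hat T$ be the image of $T$ in the coordinates $(\xi,v)$, where $v=z-f(\xi)$. Let $\hat e$ be the squared Euclidean distance from its orienting $n$-vector to the unit $n$-vector $\eta_0$ of $\R^n$. In this subsection and the next, an integral over $K\subset\Omega$ with no measure displayed is taken over $K\times\R^k$ against the Euclidean mass of $\hat T$. Thus $\int_K1=Q|K|+\frac12\int_K\hat e$. Put $\bE(\hat T,K)=\int_Ka^{-n}\hat e$, and use the same notation for competitors.

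For Lipschitz $\Psi(v)$, let $U_\Psi(\xi)$ be the value on $\Psi$ of the slice of $\hat T$ at $\xi$. Since $\partial\hat T=0$,
\begin{equation}\label{BV}
 |DU_\Psi|(K)\lesssim\operatorname{Lip}(\Psi)\int_K\sqrt{\hat e};
\end{equation}
see \cite[Proposition~3.3]{DS1}. The average $\bar v$ is $U_\Psi/Q$ for $\Psi(v)=v$, and $\bar z=\bar v+f$.

We need two approximation theorems.

\smallskip
\noindent(F4) \cite[Proposition~3.2]{DS1}. Suppose that $\int_\Omega\hat e\ll\lambda\ll1$. On compact subsets, $\hat T$ agrees with the graph of a $Q$-valued map of Lipschitz constant $C\lambda^{1/2}$ over the set where the maximal function of $K\mapsto\int_K\hat e$ is less than $\lambda$.

\smallskip
\noindent(F5) There are $\theta_0,\gamma_0>0$ with the following property. If $P\in\supp T$, $\eta$ is a constant unit simple $n$-vector and $\lambda$ is small, then
\[
 \rho^2+\rho^{-n}\!\int_{B_\rho(P)}|\vec T-\eta|^2d\|T\|\le\lambda
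 \quad\Longrightarrow\quad
 \rho^{-n}\!\int_{B_{\theta_0\rho}(P)}|\vec T-\eta|^4d\|T\|\lesssim\lambda^{1+\gamma_0}.
\]
This is a consequence of Almgren's strong approximation theorem. By compactness, $T$ is close in $B_{\rho/2}(P)$ to boundedly many parallel planes. Hence a portion of $T$ containing $\supp T\cap B_{\theta_0\rho}(P)$ has no boundary in a cylinder and has positive degree there. Embed the ambient ball isometrically in a Euclidean space. By \cite[Theorem~2.4]{DS1}, this portion is a graph with Lipschitz constant $C\lambda^{\gamma_0}$, apart from a set of mass $C\lambda^{1+\gamma_0}\rho^n$. This gives the estimate.

\begin{lemma}\label{lem:basic}
Let $(T,f)$ be a pair over $\Omega$, and let $\Omega'\Subset\Omega$.
\begin{enumerate}
\item[(a)] Let $T'-\hat T$ be a cycle with compact support over a compact set $K\subset\Omega$. If $\|Df\|_\infty+\|m\|_\infty\le\kappa$ and $\kappa$ is small, then
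\[
 \bE(\hat T,K)\le(1+C\kappa)\bE(T',K)+C\kappa^{-1}\|m\|_\infty^2 .
\]
\item[(b)] If $|v|\le\delta_0$ on $\supp\hat T$, then
\[
 \int_{\Omega'}\hat e+\sup_{\supp\hat T\cap\pi^{-1}\Omega'}|v|^2\lesssim\int_\Omega|v|^2+\|m\|_\infty^2 .
\]
\item[(c)] If $\int_\Omega\hat e\le\eps^2$ and $\eps$ is small, then $\int_{\Omega'}\hat e^2\lesssim\eps^{2+\gamma}$. The exponent $\gamma>0$ does not depend on the domains.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the coordinates $(\xi,v)$, the area integrand is a Euclidean norm on $n$-vectors. It is independent of $v$, and differs from $a^{-n}|\cdot|$ by a factor $1+O(\kappa)$. Take its differential at $\eta_0$, and discard the terms containing two or more factors $dv$. Call the resulting $n$-form $\omega$. The discarded terms are $O(\kappa\hat e)$ on unit simple $n$-vectors. So the area integrand minus $\omega$ equals $\frac12(1+O(\kappa))a^{-n}\hat e$.

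The components of $\omega$ with one factor $dv$ have coefficients $a^{-n}D\mathcal A(Df)$. Therefore
\[
 (T'-\hat T)(\omega)=-Q\int m\cdot(\bar v'-\bar v)\,d\xi .
\]
By \eqref{BV} and the Poincar\'e inequality, this is at most $C\|m\|_\infty(\bE^{1/2}+\bE)$, where $\bE=\bE(\hat T,K)+\bE(T',K)$. Minimality and Young's inequality give (a).

(b) Take concentric balls $B_\rho\Subset B_{\rho'}\subset\Omega$. Let $\chi$ be a cutoff equal to $0$ on $B_\rho$ and to $1$ outside $B_{\rho'}$, and let $T'$ be the image of $\hat T$ under $(\xi,v)\mapsto(\xi,\chi v)$. Over $B_\rho$ it is flat. Elsewhere the map preserves the $\eta_0$-component of the orienting $n$-vector, and the other components of the image are $O(\sqrt{\hat e}+|v||D\chi|)$. Hence (a) gives
\[
 \bE(\hat T,B_\rho)\lesssim\bE(\hat T,B_{\rho'}\setminus B_\rho)+(\rho'-\rho)^{-2}\int_\Omega|v|^2+\|m\|_\infty^2 .
\]
Hole filling and the usual iteration bound $\int_{\Omega'}\hat e$.

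Next, the distance $d$ to the graph of $f$ is comparable to $|v|$. By the rescaled form of \eqref{lapd}, the function $h=d^2+\|m\|_\infty^2$ satisfies $\Delta_Sh\ge-Ch$ for every $S$. The mean value inequality for stationary varifolds \cite[Sections~17--18]{Si} bounds its supremum.

(c) Put $\lambda=\eps^{4/(n+2)}$. At almost every $P$ with $\hat e(P)>C\lambda$, take the largest radius $\rho$, below a fixed small constant, for which $\int_{B_\rho(P)}\hat e\,d\|T\|\ge\lambda\rho^n$. Then $\rho^n\lesssim\eps^2/\lambda$, so $\rho^2\lesssim\lambda$. The tangent plane of the graph of $f$ varies by $O(\rho)$ on this scale. By the maximality of $\rho$, (F5) applies on $B_{5\rho/\theta_0}(P)$. It gives
\[
 \int_{B_{5\rho}(P)}\hat e^2\,d\|T\|\lesssim\lambda^{1+\gamma_0}\rho^n\le\lambda^{\gamma_0}\int_{B_\rho(P)}\hat e\,d\|T\| .
\]
Sum over a Vitali subfamily. The set $\{\hat e\le C\lambda\}$ contributes at most $C\lambda\eps^2$.
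\end{proof}

\begin{lemma}[The average is almost minimal]\label{lem:avg}
Let $\Omega''\Subset\Omega'\Subset\Omega$ be balls. Let $(T,g)$ be a pair over $\Omega$ with $m=0$ and $|v|\le\eps$, where $\eps$ is small. Then there is a function $g'$ on $\Omega'$ with minimal graph such that
\[
 \|g'-g\|_{C^5}\lesssim\eps,\qquad\int_{\Omega'}|\bar z-g'|\,d\xi\lesssim\eps^2 .
\]
If the fibers of $\supp T$ over $\Omega'$ have diameter at most $\sigma$, then $|z-g'|\lesssim\sigma+\eps^{3/2}$ on $\supp T$ over $\Omega''$.
\end{lemma}

\begin{proof}
We shrink $\Omega$ finitely many times. By Lemma~\ref{lem:basic}(b), $\int\hat e\lesssim\eps^2$. Expand about $\eta_0$ the first variation under the maps $(\xi,v)\mapsto(\xi,v+s\varphi(\xi))$. The constant term integrates to zero because $m=0$. This leaves
\[
 \Bigl|\int a^{-n}D^2\mathcal A(Dg)[D\bar v,D\varphi]\Bigr|\lesssim\eps^2\|D\varphi\|_\infty .
\]
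The linearized operator $\mathcal L$ on the left is coercive. Solutions of its Dirichlet problem satisfy $\|D\varphi\|_\infty\lesssim\|\mathcal L\varphi\|_{L^{2n}}$. By duality, $\bar v$ is within $C\eps^2$ in $L^1$ of a solution $h$ of $\mathcal Lh=0$. All interior derivatives of $h$ are $O(\eps)$. The contraction principle in $C^{2,1/2}$ now gives a minimal graph $g'=g+h+O(\eps^2)$. The $C^5$ bound follows from interior estimates.

The fibers that contain more than $Q$ points, counted with multiplicity, carry mass $O(\eps^2)$. In almost every other fiber, $\bar z$ is a convex combination of the points. Since $|z-g'|\lesssim\eps$ everywhere, we get $\int_{\Omega'}|z-g'|^2\lesssim\sigma^2+\eps^3$. Apply Lemma~\ref{lem:basic}(b) to $(T,g')$.
\end{proof}

\subsection{Interior blow-up}

\begin{lemma}\label{lem:blow}
Let $(T_j,f_j)$ be pairs over $\Omega$ such that
\[
 a_j\to a,\qquad\|Df_j\|_\infty\to0,\qquad|v|\lesssim\eps_j\to0,\qquad\|m_j\|_\infty=o(\eps_j).
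\]
Along a subsequence there is a continuous $Q$-valued $u\in W^{1,2}_{\rm loc}$ which minimizes $\int a^{-n}|Du|^2d\xi$ under compactly supported changes and has the following properties.
\begin{enumerate}
\item[(a)] The sets $\{(\xi,v/\eps_j):(\xi,v)\in\supp\hat T_j\}$ converge locally in the Hausdorff sense to the graph of $u$.
\item[(b)] $\int\Psi(\xi,v/\eps_j)\,d\|\hat T_j\|\to\int\sum_i\Psi(\xi,u_i)\,d\xi$ for $\Psi\in C_c(\Omega\times\R^k)$.
\item[(c)] $\int_Ua^{-n}|Du|^2d\xi\le\liminf\eps_j^{-2}\bE(\hat T_j,U)$ for open $U\subset\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: minimality.} In this step we do not use the bound on $v$, but only its consequence $\int\hat e\lesssim\eps_j^2$ on compact sets. Apply (F4) with $\lambda=\eps_j^{\gamma/4}$, and let $h_j$ be the approximation. On a ball where the average of $\hat e$ is at least $\lambda$, a fixed fraction of $\int\hat e$ comes from the set $\{\hat e>c\lambda\}$. By Vitali's lemma and Lemma~\ref{lem:basic}(c), the set where the maximal function is at least $\lambda$ has measure $O(\lambda^{-2}\eps_j^{2+\gamma})$. Over this set, $\hat T_j$ and the graph of $h_j$ have mass $O(\eps_j^{2+\gamma/2})$. Thus the measures $\eps_j^{-2}\bE(\hat T_j,\cdot)$ and $\eps_j^{-2}a_j^{-n}|Dh_j|^2d\xi$ have a common subsequential limit $\mu$.

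By concentration compactness \cite[Section~4]{DS1}, there are $Q_l$-valued $W^{1,2}$ maps $\zeta^l$ and vectors $b_j^l$ with the following properties. The $L^2$ distance between $h_j/\eps_j$ and the sum of the translated maps $\zeta^l+b_j^l$ tends to zero, and $a^{-n}|D\zeta|^2d\xi\le\mu$, where $\zeta=(\zeta^l)_l$.

Let $\zeta'$ agree with $\zeta$ outside a compact set $K$, and let $\sigma>0$. Choose small neighborhoods $K\subset U\Subset V$ such that $\mu(\overline V\setminus U)<\sigma$, and $\chi\in C^\infty_c(V;[0,1])$ with $\chi=1$ on $U$. Then approximate $\zeta'$ by Lipschitz maps $g^l$, in $L^2$ and in energy. Let $g_j$ be the sum of the maps $g^l+b^l_j$, and set
\[
 h_j'=\eps_j\,\varrho\bigl((1-\chi)\iota(h_j/\eps_j)+\chi\,\iota(g_j)\bigr).
\]
The maps $h_j$ and $\eps_jg_j$ have Lipschitz constants and $L^2$ distance tending to zero. Their uniform distance therefore tends to zero, and so does $\operatorname{Lip}(h'_j)$. If the approximation of $\zeta'$ is good enough, then
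\[
 \limsup\eps_j^{-2}\int_Va^{-n}|Dh'_j|^2d\xi\le\int_Va^{-n}|D\zeta'|^2d\xi+C\sigma .
\]
Along a suitable hypersurface between $\supp\chi$ and $\partial V$, the slices of $\hat T_j$ and of the graph of $h_j$ differ by a cycle of mass $O(\eps_j^{2+\gamma/2})$. By the isoperimetric inequality, this cycle has a nearby filling of mass $o(\eps_j^2)$. We can thus glue the graph of $h'_j$ into $\hat T_j$.

Apply Lemma~\ref{lem:basic}(a), with $\kappa\to0$ slowly. It gives $\mu(U)\le\int_Va^{-n}|D\zeta'|^2d\xi+C\sigma$. Hence each $\zeta^l$ is a minimizer, and the choice $\zeta'=\zeta$ gives $\mu=a^{-n}|D\zeta|^2d\xi$. When $|v|\lesssim\eps_j$, no translations are needed. We then obtain $u$ together with (b) and (c).

\emph{Step 2: decay.} Step 1, (F2) and a contradiction argument give $\theta,\delta_1>0$ with the following property. If a pair over $B_1$ satisfies $\|Df\|_\infty+|a'|\le\delta_1$, $\int_{B_1}\hat e\le\eps^2\le\delta_1^2$ and $\|m\|_\infty\le\delta_1\eps$, then $\int_{B_\theta}\hat e\le\theta^{n-2+\alpha}\eps^2$.

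Iterate this statement from a fixed small radius $\rho_0$. For a large constant $K$, define $\rho_j$ by $\rho_j^{2-\alpha}=K\eps_j^2$, so that $\rho_j=o(\eps_j)$. Locally uniformly in $\xi$, we obtain
\begin{equation}\label{morrey}
 \int_{B_\rho(\xi)}\hat e\le C\eps_j^2\rho^{n-2+\alpha}\qquad(\rho_j\le\rho\le\rho_0),
\end{equation}
with $C$ independent of $K$. By (c) and Morrey's lemma, $u$ is continuous.

\emph{Step 3: supports.} By (b), every point of the graph of $u$ is a limit of points of the stretched supports. Conversely, let $(\xi_j,v_j)\in\supp\hat T_j$ with $(\xi_j,v_j/\eps_j)\to(\xi,b)$. Fix $\kappa>0$ and put $\Psi(v)=(\kappa\eps_j-|v-v_j|)_+$. Then
\[
 \int_{B_{\rho_j}(\xi_j)}U_\Psi\,d\xi=\int_{B_{\rho_j}(\xi_j)}\Psi\,(1-\hat e/2)\ge(c-C/K)\kappa\eps_j\rho_j^n .
\]
Here we used the lower density bound, the relation $\rho_j=o(\eps_j)$, and \eqref{morrey}. Fix $K$ so large that $C/K\le c/2$.

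By \eqref{BV}, \eqref{morrey} and the Poincar\'e inequality on dyadic balls, the means of $U_\Psi$ on $B_{\rho_j}(\xi_j)$ and $B_\rho(\xi_j)$ differ by $O(\eps_j\rho^{\alpha/2})$. Divide by $\eps_j$, let $j\to\infty$, and then let $\rho\to0$. This gives $\sum_i(\kappa-|u_i(\xi)-b|)_+>0$. Since $\kappa$ is arbitrary, $b$ is a value of $u(\xi)$.
\end{proof}

\subsection{A center manifold at infinity}

From now on $T$ is $\delta$-normalized. Constants depend only on $n,k,Q$ unless stated otherwise. Let $\gamma$ be the exponent of Lemma~\ref{lem:basic}(c) for magnifications of small balls. Fix an integer $N\ge\max\{n+14,\,1+3/\gamma\}$ and put $\ell_j=32^{-j}$. Let $\osc(\xi)$ be $y^{-1}$ times the Euclidean diameter of the fiber of $\supp T$ over $\xi$.

\begin{proposition}\label{prop:cm}
If $\delta$ is small, there are a function $f\in C^4(\cD_{20},\R^k)$, with graph $M$, and a function $\ell:\cD_{20}\to\{0\}\cup\{\ell_j\}$ such that the following hold for $\xi\in\cD_{10}$ and $\ell=\ell(\xi)$.
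\begin{enumerate}
\item[(a)] We have $|f-f_\Gamma|\lesssim\delta y^2$, $|\partial_yf|\lesssim\delta y$, $|Df|\lesssim\delta|\xi|$ and $|D^2f|+y|D^3f|\lesssim\delta$. In particular $|A|+|\nabla A|\lesssim\delta y$.
\item[(b)] Over $B(\xi,3\ell)$, we have $d\lesssim\ell^N$ on $\supp T$ and $|\bH|+|\nabla\bH|\lesssim\ell^{2N-6}$ on $M$. If $\ell=0$, this holds with every small $\ell_j$ in place of $\ell$.
\item[(c)] If $\ell>0$, then $\osc\gtrsim\ell^N$ somewhere in $B(\xi,\ell)$. For every ball $B'\subset B(\xi,\ell)$ of radius $\ell/10$, the integral of $d^2$ over $\pi^{-1}B'$, against the hyperbolic mass of $T$, is at least $c\,\ell^{n+2N}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We fix $j_0$ large and then take $\delta$ small. For $j\ge j_0$, let $G_j$ be the set of $\xi\in\cD_{20}$ such that $\osc\le\ell_i^N$ on $B(\xi,16\ell_i)$ for all $j_0\le i\le j$. Then $G_{j_0}=\cD_{20}$. Set $\ell=\ell_j$ on $G_j\setminus G_{j+1}$ and $\ell=0$ on $\bigcap G_j$. The first assertion of (c) is immediate. Since $\osc\lesssim\delta y$, it implies
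\begin{equation}\label{elly}
 \ell^N\lesssim\delta y .
\end{equation}

\emph{Step 1: local minimal graphs.} For $\xi\in G_j$ we find a function $g_{\xi,j}$ on $B(\xi,16\ell_j)$, with minimal graph, such that:
\begin{itemize}
\item $|z-g_{\xi,j}|/y\le C_1\ell_j^N$ on $\supp T$ over $B(\xi,8\ell_j)$;
\item the mean of $|\bar z-g_{\xi,j}|/y$ on $B(\xi,16\ell_j)$ is at most $\ell_j^{2N-2}$.
\end{itemize}
Start with the vertical plane $g_{\xi,j_0-1}$ tangent to $\Gamma$ below $\xi$. It has the first property when $\delta$ is small.

Given $g_{\xi,j-1}$, magnify by $1/(\ell_jy)$. Apply Lemma~\ref{lem:avg} to the balls of radii $8\ell_j$, $16\ell_j$ and $32\ell_j$, with $\eps=CC_132^N\ell_j^{N-1}$. The new height is at most $C(\ell_j^N+\ell_j\eps^{3/2})$, and the mean error is at most $C\ell_j\eps^2$. Here $C$ does not depend on $C_1$. So the induction closes if $C_1=2C$ and $j_0$ is large. Moreover $y^{l-1}|D^l(g_{\xi,j}-g_{\xi,j-1})|\lesssim\ell_j^{N-l}$ for $l\le5$. Thus slopes remain small and the scaled $C^5$ norms remain bounded.

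\emph{Step 2: gluing.} The difference of two minimal graphs solves a linear elliptic system. By the second property and interior estimates,
\begin{equation}\label{overlap}
 y^{l-1}|D^l(g-g')|\lesssim\ell_j^{2N-2-l}\qquad(l\le4)
\end{equation}
in two situations. The first is $g=g_{\xi,j}$, $g'=g_{\xi,j-1}$, on $B(\xi,5\ell_j)$. The second is $g=g_{\xi,j}$, $g'=g_{\xi',j}$, on $B(\xi,3\ell_j)$, when $\xi'\in B(\xi,8\ell_j)$.

Choose a maximal $\ell_j$-separated subset of $G_j$. For $\xi$ in this subset, choose $\theta_{\xi,j}\ge0$ supported in $B(\xi,5\ell_j)$, with $y^l|D^l\theta_{\xi,j}|\lesssim\ell_j^{-l}$. We require that their sum be at most $1$, and equal to $1$ within distance $3\ell_j$ of $G_j$. Define
\[
 f_{j_0}=\sum_\xi\theta_{\xi,j_0}g_{\xi,j_0},\qquad
 f_j=f_{j-1}+\sum_\xi\theta_{\xi,j}(g_{\xi,j}-f_{j-1}).
\]
For every $\xi\in G_j$, the difference $f_j-g_{\xi,j}$ satisfies \eqref{overlap} on $B(\xi,3\ell_j)$. Since $5\ell_j<3\ell_{j-1}$, the difference $f_j-f_{j-1}$ satisfies \eqref{overlap} everywhere. Hence $f_j$ converges to some $f\in C^4$. For $\xi\in G_j$ and $l\le4$,
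\[
 y^{l-1}|D^l(f-g_{\xi,j})|\lesssim\ell_j^{2N-6}\quad\text{on }B(\xi,3\ell_j).
\]
This proves (b), and also bounds $\nabla^2\bH$ by $C\ell^{2N-6}$.

\emph{Step 3: proof of (a).} Every fiber of $\supp T$ is nonempty. So (b) and \eqref{elly} give $|f-f_\Gamma|\lesssim\delta y^2$, and show that $\bH$ is $O(\delta y)$ in $C^2$. On $B(\xi,1/2)$, subtract from $f$ the affine function whose graph is the vertical plane tangent to $\Gamma$ below $\xi$. Schauder estimates for the difference give (a).

\emph{Step 4: the lower bound in (c).} If it fails, there are counterexamples with $\delta\to0$ for which the ratio of the integral to $\ell^{n+2N}$ tends to zero. By \eqref{elly}, $\ell\to0$. Magnify $B(\xi,3\ell)$ to unit size and apply Lemma~\ref{lem:blow} with $\eps=\ell^{N-1}$. Its hypotheses follow from (a) and (b). The limit is a Dirichlet minimizer which equals $Q\cur0$ on a ball, and hence everywhere. By Lemma~\ref{lem:blow}(a), this contradicts the lower bound on $\osc$.
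\end{proof}

Let $d^*(\xi)$ be the supremum of $d$ on $\supp T$ over $B(\xi,1/10)$. By (c), $\ell^N\lesssim d^*$, and by (a), $d^*\lesssim\delta y$. So (b) gives
\begin{equation}\label{Hd}
 |\bH|\lesssim(d^*)^{3/2}\lesssim y^{1/2}d^* .
\end{equation}
This holds on $M$ over $\xi$, and at $p(P)$ for $P\in\supp T$ over $\xi$.

\subsection{A barrier with the sharp exponent}

For $q\in\{y=0\}$, $s\in\{0,n-1\}$, $1\le\lambda\le64$ and $\mu>0$, put
\[
 W=y^n-y^{n+1/4}+\lambda y^s|P-q|^{n+1-s}+\mu y^{-1/2}.
\]

\begin{lemma}\label{lem:touch}
Let $d$ be the distance to a submanifold with $|A|\le C_2y$. There is $y_1=y_1(n,k,C_2)>0$ with the following property. If $d/W$, restricted to $\supp T$, has a positive local maximum at a point where $y\le y_1$ and $d\le C_2y$, then $|\bH|\ge\frac18y^{1/4}d$ at that point.
\end{lemma}

\begin{proof}
We use \eqref{hess}. For small $y$, the quantity $\Delta_S(y^n-y^{n+1/4})$ is increasing in $|\nabla^S\log y|^2\in[0,1]$. It is therefore at most $n(y^n-y^{n+1/4})-\frac12y^{n+1/4}$. Also $\Delta_Sy^{-1/2}\le(n-1)y^{-1/2}$. For $V=y^s|P-q|^{n+1-s}$ we have $\Delta_Sy^s\le0$, and so
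\[
 \Delta_SV\le C\frac{y}{|P-q|}V\le(n-1)V+Cy^{n+1}.
\]
Together these give $\Delta_SW\le(n-\frac14y^{1/4})W$ for small $y$ and all $S$. Moreover $|\nabla W|\lesssim W$.

Let $\kappa$ be the maximum value, and apply (F1) to $d-\kappa W$. We get a plane $S$ with $|\nabla^Sd|\lesssim d$ and $\Delta_Sd\le(n-\frac14y^{1/4})d$. On the other hand, $d\,\Delta_Sd=\Delta_S(d^2/2)-|\nabla^Sd|^2$ and $\beta\ge|\nabla^Sd|^2$. So \eqref{lapd} gives $\Delta_Sd\ge(n-Cy)d-|\bH|$. Compare the two inequalities.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $M$ be the center manifold and $r\le1$. If $d\le\eps$ on $\supp T$ over $\cD_{2r}$, then $d\lesssim\eps(y/r)^n$ on $\supp T$ over $\cD_r$.
\end{lemma}

\begin{proof}
Dilate so that $r=1$. This preserves \eqref{Hd} and the bounds $|A|,d\lesssim y$. Let $q\in\Gamma$ have $|x(q)|\le1$, and take $s=0$ and $\lambda=1$. The function $d/W$ tends to zero as $y\to0$. So it attains its maximum $\kappa$ on $\supp T\cap\{|P-q|\le y_1\}$, and we may assume $\kappa>0$.

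Suppose that the maximum point has $|P-q|\le y_1/2$. Since $W$ varies by a bounded factor on unit balls, $d^*\lesssim d$ at that point. Then \eqref{Hd} contradicts Lemma~\ref{lem:touch}, if $y_1$ is small. Thus $|P-q|>y_1/2$, and $\kappa\lesssim\eps$. Let $\mu\to0$, and evaluate at the points $P$ with $x(P)=x(q)$.
\end{proof}

In particular,
\begin{equation}\label{sharp}
 d\lesssim\delta y^n\ \text{ over }\cD_1,\qquad\ell^N\lesssim y^n\le y^2\ \text{ on }\cD_{1/2}.
\end{equation}

\subsection{The frequency function at infinity}

In this subsection we assume that $\supp T$ is not contained in $M$ in any neighborhood of $0$. Integrals are taken against the hyperbolic mass of $T$, and $S$ is the oriented tangent plane of $T$. We use the notation of Section~\ref{sec:tube}. Note that $e\lesssim\hat e+d^2$.

Put $t=\log|P|$ and $\tau=t\circ p$, so that $|\nabla\tau|\approx y/|p|$. For $0<r\le1/4$, set
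\[
 \phi=\bigl(1-|p|^2/r^2\bigr)_+^3,\qquad\psi=r\partial_r\phi=-\partial_\tau\phi .
\]
The error terms will be controlled by
\[
 \mathcal R=e^2+de+d^3+y^{-1}(|\bH|+|\nabla\bH|)d,\qquad
 \Theta=\sup\{\ell(\pi P):P\in\supp T,\ |p(P)|<r\}.
\]
By \eqref{elly}, $\Theta$ is small when $\delta$ is.

\begin{lemma}\label{lem:err}
For each weight $\varpi\in\{\phi,\psi,\psi|\nabla\tau|^2\}$, we have $\int\varpi\mathcal R\lesssim\Theta\int\varpi d^2$. Moreover $\Theta^{n+5N+3}\lesssim\int\phi d^2$.
\end{lemma}

\begin{proof}
Let $P\in\supp T$ satisfy $|p(P)|<r$. Put $\xi=\pi P$, and suppose that $\ell=\ell(\xi)>0$. We use Proposition~\ref{prop:cm}(b), and Lemma~\ref{lem:basic}(b),(c) with $\eps=C\ell^{N-1}$. They show that, over $B(\xi,\ell)$,
\[
 \int e\lesssim\ell^{n+2N-2},\qquad\int e^2\lesssim\ell^{n+(2+\gamma)(N-1)} .
\]
By \eqref{sharp}, $y^{-1}\lesssim\ell^{-N/2}$. Our choice of $N$ now gives $\int\mathcal R\lesssim\ell^{n+2N+1}$ over $B(\xi,\ell)$. Over $\{\ell=0\}$ we have $d=0$. Also $e=0$ almost everywhere there, by the first estimate and Lebesgue differentiation.

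Let $B'$ be the ball of radius $\ell/10$ centered at $\xi-\frac12\ell y\,\xi/|\xi|$. On $\supp T$ over $B'$, we have $r-|p|\ge r-|p(P)|+\ell y/4$. Over $B(\xi,\ell)$, we have $r-|p|\le r-|p(P)|+C\ell y$, while $|p|$ and $y$ vary by bounded factors. Hence the supremum of $\varpi$ over $B(\xi,\ell)$ is at most a constant times its infimum over $B'$. Proposition~\ref{prop:cm}(c) yields
\[
 \int_{\pi^{-1}B(\xi,\ell)}\varpi\mathcal R\lesssim\ell\int_{\pi^{-1}B'}\varpi d^2 .
\]
For each $\ell_j\le\Theta$, cover the points $\xi$ as above with $\ell(\xi)=\ell_j$ by such balls, with bounded overlap. Summing over the balls and then over $j$ proves the first claim.

Finally, $\phi\gtrsim(\ell y)^3\gtrsim\ell^{3N+3}$ over $B'$. With Proposition~\ref{prop:cm}(c), this proves the second claim.
\end{proof}

Let $\mathbf n=\nabla\tau/|\nabla\tau|$, and let $\perp_S$ denote projection to the orthogonal complement of $S$. Define
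\[
 \sD=2\int\phi\Lambda,\quad
 \sH=\int\psi d^2|\nabla^S\tau|^2,\quad
 \sE=\int\psi d\,\langle\nabla^S\tau,\nabla^Sd\rangle,\quad
 \sG=\int\psi|\mathbf n^{\perp_S}|^2 .
\]
By \eqref{sharp} and Lemma~\ref{lem:basic}(b), the integral of $e+d^2+|\bH|d$ on a unit ball at height $y$ is $O(y^{2n})$. So these quantities are finite. A prime will denote $r\,d/dr$. By \eqref{Lam} and Lemma~\ref{lem:err},
\begin{equation}\label{comp}
 \sD\approx\int\phi(e+d^2),\qquad\sG\lesssim\int\psi(e+d^2)\approx\sD',\qquad\sH\approx\int\psi d^2|\nabla\tau|^2 .
\end{equation}
In particular $\sD$ and $\sH$ are positive, and $\Theta\lesssim\sD^{\gamma_1}$ with $\gamma_1=1/(n+5N+3)$.

\begin{proposition}\label{prop:freq}
There is a constant $C_T$, depending on $T$, such that $\sD\le C_T\sH$ and $\sH'\le C_T\sH$ for $0<r\le1/4$.
\end{proposition}

\begin{proof}
We prove the four relations
\begin{gather}
 \sE^2\le\sG\sH,\qquad|\sE-\sD|\lesssim\Theta\sD,\label{f1}\\
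 |\sH'-2\sE|\lesssim r\sH,\qquad|\sD'-2\sG|\lesssim r\sD+\Theta\sD'.\label{f2}
\end{gather}
The vector fields below must be multiplied by a cutoff function of $y\circ p$, passing from $0$ to $1$ between heights $\sigma$ and $2\sigma$. In each identity, the new term is $O(\sigma^{-1}(e+d^2+|\bH|d))$. It is supported in a layer covered by $O(\sigma^{1-n})$ unit balls. Its integral is thus $O(\sigma^n)$, and we omit it.

\emph{Proof of \eqref{f1}.} Since $\nabla d$ is orthogonal to $\mathbf n$, we have $|\langle\nabla^S\tau,\nabla d\rangle|\le|\nabla^S\tau|\,|\mathbf n^{\perp_S}|$. The Cauchy--Schwarz inequality gives the first relation. Stationarity with the field $\phi\nabla(d^2/2)$ gives $\sE=\int\phi\,\Delta_S(d^2/2)$. By \eqref{lapd} and \eqref{Lam}, $\Delta_S(d^2/2)=2\Lambda+O(\mathcal R)$. Lemma~\ref{lem:err} gives the second relation.

\emph{The derivative of $\sH$.} Stationarity with the field $\psi d^2\nabla\tau$ gives
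\[
 \sH'=2\sE+\int\psi d^2\Delta_S\tau .
\]
By Proposition~\ref{prop:cm}(a), the Euclidean normal component of the position vector of $M$ satisfies $|P^\perp|\lesssim|P|^2$. The components of $\nabla t$ and $\nabla\log y$ normal to $M$ are therefore $O(y)$. In $\Hyp$, the vectors $\nabla t$ and $\nabla\log(|P|/y)$ are orthogonal. So \eqref{hess} gives $|\Delta_Mt|\lesssim y^2$ and $|\nabla^2_Mt|\lesssim|\nabla t|$.

The Hessian of $\tau$ has zero vertical block, because the fibers are totally geodesic. Its mixed block is $O((|A|+d)|\nabla\tau|)$. Its horizontal block is $O(|\nabla\tau|)$, with trace $\Delta_Mt+O(d|\nabla\tau|)$. Since $d\lesssim y^2$, we obtain $|\Delta_S\tau|\lesssim(e+y|p|)|\nabla\tau|$. Hence
\[
 d^2|\Delta_S\tau|\lesssim r(de+d^2)|\nabla\tau|^2 .
\]
Lemma~\ref{lem:err} gives the first relation in \eqref{f2}.

\emph{The derivative of $\sD$.} On $M$, let $Y=\nabla^Mt/|\nabla^Mt|^2$. The position field $K=P$ is a Killing field of $\Hyp$, and
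\[
 Y=\bigl(1-|P^\perp|^2/|P|^2\bigr)^{-1}K^\top .
\]
The scalar factor has hyperbolic gradient $O(y|P|)$. The Lie derivative of $g_M$ along $K^\top$ is $2\langle A,K^\perp\rangle=O(|P|^2)$. Therefore, where $|P|<r$,
\[
 |Y|+|\nabla Y|\lesssim r/y,\qquad|\mathcal L_Yg_M|\lesssim r .
\]
The field $Y$ is large near infinity, but it is almost a Killing field. Let $\tilde Y$ be its horizontal lift. We compute the blocks of $\mathcal L_{\tilde Y}g_\Hyp$.
\begin{itemize}
\item The vertical block vanishes, since the flow maps fibers isometrically to fibers.
\item The mixed block comes from the curvature of the normal connection, which is $O(|A|^2)$. It is $O(|Y||A|^2d)=O(rd)$.
\item The horizontal block is the Lie derivative of $g_M(\mathcal B\cdot,\mathcal B\cdot)$. Since $\tilde Yd=0$, it is $O(r+|Y||\nabla A|d+|\nabla Y||A|d)=O(r)$. Half its trace is $\Div_MY+\tilde Y\log J$.
\end{itemize}
Differentiating $\det\mathcal B$, we find $|\tilde Y\log J|\lesssim|Y|(|\nabla\bH|d+|A||\nabla A|d^2)$. Consequently,
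\begin{equation}\label{divY}
 \Div_S\tilde Y=\Div_MY+O\bigl(r(e+d^2+\mathcal R)\bigr).
\end{equation}

Put $Z=\phi\tilde Y$ and $\omega=p^*\mathrm{vol}_M$. Stationarity gives $\int\Div_SZ=0$. Since $\omega$ is closed and $\partial T=0$, we also have $T(\mathcal L_Z\omega)=0$. Here $\mathcal L_Z\omega=(\phi\Div_MY-\psi)\omega$, because $Yt=1$. Subtracting the two identities gives
\[
 \int\phi\bigl(\Div_S\tilde Y-\Div_MY+\Lambda\Div_MY\bigr)
 =\int\psi\bigl(\Lambda-\langle(\nabla\tau)^{\perp_S},\tilde Y^{\perp_S}\rangle\bigr).
\]
The left side is $O(r\sD)$ by \eqref{divY}. The vectors $\tilde Y$ and $\nabla\tau/|\nabla\tau|^2$ are horizontal, and agree up to a relative error $O(d)$. So the right side is $\frac12\sD'-\sG+O(\int\psi de)$. Lemma~\ref{lem:err} completes the proof of \eqref{f2}.

\emph{Conclusion.} We have $\sE\approx\sD$ and $\sE/\sH\le\sG/\sE$. Using \eqref{comp}, we get
\[
 \Bigl(\log\frac{\sD}{\sH}\Bigr)'\ge2\sG\Bigl(\frac1{\sD}-\frac1{\sE}\Bigr)-Cr-C\Theta\frac{\sD'}{\sD}
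 \ge-Cr-C\sD^{\gamma_1-1}\sD' .
\]
Thus $\log(\sD/\sH)+Cr+C\sD^{\gamma_1}$ is nondecreasing, and $\sD/\sH$ is bounded as $r\to0$. The bound on $\sH'$ follows from \eqref{f2}.
\end{proof}

\subsection{Blow-up at infinity}

Consider minimizers $T_j$ over $\cD_R$ without boundary, of degree $Q$, and with uniformly bounded mass in hyperbolic unit balls. Consider also $f_j\in C^3(\cD_R,\R^k)$, and numbers $\eps_j,\delta_j\to0$. We call the sequence \emph{admissible} if
\begin{gather*}
 |Df_j|+|D^2f_j|+y^{-1}|\partial_yf_j|\le\delta_j,\qquad|\bH_j|\le\delta_j\eps_jy^{n+1/2},\\
 |w_j|\le C\ \text{ on }\supp T_j,\qquad\text{where}\quad w_j(P)=\frac{z-f_j(\xi)}{\eps_jy^{n+1}} .
\end{gather*}
Here $\bH_j$ is the mean curvature of the graph of $f_j$. Horizontal translations preserve admissibility. So does magnification by $1/\rho\ge1$, if $\eps_j$ is replaced by $\rho^n\eps_j$. Neither operation changes the values of $w_j$.

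For a $Q$-valued function $w(x,y)$, define $\tilde w(x,y')=w(x,|y'|)$ for $y'\in\R^{n+3}$. This is a function on a subset of $\R^{2n+2}$. We call $\{y'=0\}$ the \emph{axis}.

\begin{proposition}\label{prop:bdry}
An admissible sequence has a subsequence with a $Q$-valued limit $w$ in the following sense. The function $\tilde w$ is a Dirichlet minimizer in $B_R\subset\R^{2n+2}$; in particular, $w$ is continuous up to $y=0$. The sets $\{(\pi P,w_j(P)):P\in\supp T_j\}$ converge to the graph of $w$, locally in the Hausdorff sense in $\{|\xi|<R,\ y\ge0\}\times\R^k$.
\end{proposition}

\begin{proof}
\emph{Step 1: the limit.} Apply Lemma~\ref{lem:blow}, with $a=y$, on an exhaustion of $\cD_R$. We get a limit $u=y^{n+1}w$ with $w$ bounded, and the asserted convergence holds in $\{y>0\}$. We have
\begin{equation}\label{lift}
 y^{-n}|Du|^2=y^{n+2}|Dw|^2+(n+1)\partial_y\bigl(y^{n+1}|w|^2\bigr).
\end{equation}
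So $w$ minimizes $\int y^{n+2}|Dw|^2$ under compactly supported changes in $\cD_R$.

By Lemma~\ref{lem:basic}(b) and Lemma~\ref{lem:blow}(c), the layer $\sigma<y<2\sigma$ locally contributes $O(\sigma^{n+1})$ to this integral. Hence $\tilde w\in W^{1,2}_{\rm loc}(B_R)$. A competitor for $\tilde w$ may be assumed bounded. The axis has codimension $n+3>2$. Using (F3) and a cutoff, we can therefore make the competitor equal to $\tilde w$ near the axis, at an arbitrarily small cost in energy. For almost every $\theta\in S^{n+2}$, its restriction to the half-space $y'=y\theta$ is then a competitor for $w$. Integration in $\theta$ shows that $\tilde w$ is minimizing.

\emph{Step 2: reduction.} Let $q$ be a point with $y=0$. Let $b_1,b_2,\dots$ be the distinct values of $w(q)$, and put $\sigma_j(P)=\min_i|w_j(P)-b_i|$. Let $\eta>0$ be so small that the $b_i$ are more than $30\eta$ apart. It suffices to prove that $\sigma_j<10\eta$ on $\supp T_j$ over a fixed neighborhood of $q$, for large $j$.

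After a translation and a magnification, $q=0$ and all values of $w$ on $\cD_2$ are within $\eta$ of some $b_i$. By Step 1, $\sigma_j\le2\eta$ over any compact subset of $\cD_2$, for large $j$. Let
\[
 \Omega=\{|x|\le\tfrac12+y^{1/2},\ 0<y\le y_1\},
\]
where $y_1$ is small depending on $\eta$. Suppose that, for infinitely many $j$, some point of $\supp T_j$ over $\Omega$ has $\sigma_j\ge10\eta$. Choose such a point $P_j$ of greatest height $y_j$. Then $y_j\to0$.

\emph{Step 3: a barrier for each cluster.} Let $q_j$ be the boundary point of the graph of $f_j$ with the same $x$-coordinate as $P_j$. Set
\[
 U_j=\{2y_j\le y\le y_1,\ |P-q_j|^2\le y/16\}.
\]
Since $2^{-1/2}+\frac14<1$, this set lies over $\Omega$. It also lies strictly above height $y_j$. Hence $\sigma_j<10\eta$ on $\supp T_j\cap U_j$. This set is therefore the union of the disjoint compact clusters $\{|w_j-b_i|\le10\eta\}$.

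Let $d_i$ be the distance to the graph of $f_j+\eps_jy^{n+1}b_i$. Then $d_i=(1+o(1))\eps_jy^n|w_j-b_i|$. The mean curvature of the graph of a function $f$ is comparable in norm to
\[
 y\,\bigl|g^{\alpha\beta}\partial_\alpha\partial_\beta f-ny^{-1}\partial_yf\bigr|,
\]
where $g$ is the induced Euclidean metric. The function $y^{n+1}$ is annihilated by $\partial_y^2-ny^{-1}\partial_y$, and $g^{yy}=1+O(y^2)$. So the shifted graph has $|A|\lesssim y$ and $|\bH|\lesssim\eps_jy^{n+1/2}$.

Take the barrier $W$ centered at $q_j$, with $s=n-1$, $\lambda=64$ and $\mu=4(2y_j)^{n+1/2}$. We claim that $d_i\le3\eta\eps_jW$ on the $i$-th cluster. On the top of $U_j$ this holds because $\sigma_j\le2\eta$. On the rest of $\partial U_j$ it holds because $W\ge4y^n$. At an interior maximum of $d_i/W$ exceeding $3\eta\eps_j$, Lemma~\ref{lem:touch} would give $|\bH|\ge\frac18\eta\eps_jy^{n+1/4}$. This is impossible if $y_1$ is small, and the claim follows. Thus, on $\supp T_j\cap U_j$,
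\begin{equation}\label{reset}
 \sigma_j\le(3+o(1))\,\eta\Bigl(1+64\frac{|P-q_j|^2}{y}+4\Bigl(\frac{2y_j}{y}\Bigr)^{n+1/2}\Bigr).
\end{equation}

\emph{Step 4: a Liouville argument.} Translate $q_j$ to the origin and magnify by $1/y_j$. Step 1 gives a limit $w_\infty$ for which $\tilde w_\infty$ is a bounded entire minimizer. By (F2), it is constant. By \eqref{reset}, the values of $w_\infty(0,100)$ are within $4\eta$ of the set $\{b_i\}$. But the points $P_j$ give a value of $w_\infty(0,1)$ at distance at least $10\eta$ from that set. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:linear}
Suppose that $\tilde w$ is a Dirichlet minimizer in a ball centered on the axis, and is not $Q$ copies of a single-valued function. Let $Z$ be the set of points of the axis at which all $Q$ values of $w$ coincide. Then $\cH^s(Z)=0$ for every $s\ge0$ with $s>n-3$.
\end{lemma}

\begin{proof}
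Subtract the average, so that $Z$ is the zero set of $\tilde w$ on the axis. Suppose that $\cH^s(Z)>0$. We apply Federer's dimension reduction as in \cite[Chapter~3]{DS0}, taking all tangent functions at points of the axis. This preserves axial symmetry and the vanishing of the average. Each step after the first adds a direction of translation invariance along the axis, and a further step is possible while there are fewer than $s$ such directions.

We arrive at a nonzero axially symmetric minimizer with zero average. It is homogeneous of some degree $\kappa>0$, and invariant along an $(n-2)$-dimensional subspace of the axis. So it is given by a function of $(x_1,y)$.

A singular point with $y>0$ would generate, by dilations and symmetries, a singular set of codimension one in $\R^{2n+2}$. By (F2) there is none. The half-plane $\{y>0\}$ is simply connected. The function is therefore a sum of global homogeneous sheets, any two of which are identical or disjoint.

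Each sheet defines a locally bounded harmonic function on $\R\times\R^{n+3}$ off the axis, and so extends harmonically across it. It is thus an $O(n+3)$-invariant harmonic polynomial of degree $\kappa$. Every such polynomial is a vector multiple of the zonal harmonic of that degree, which vanishes somewhere in $\{y>0\}$. All sheets meet there, so they are identical. As their average is zero, they all vanish. This is a contradiction.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{The dimension bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The last assertion follows from Lemma~\ref{lem:loc}, Proposition~\ref{prop:cm}(a) and \eqref{sharp}.

For the rest, fix $s\ge0$ with $s>n-3$. We show that $\cH^s(\Sing T)=0$. When $n=2$, the choice $s=0$ says that $\Sing T$ is empty. By Lemma~\ref{lem:loc} we may work near the origin, with $T$ normalized of degree $Q\ge1$. We argue by induction on $Q$.

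Say that $T$ \emph{splits} at $q\in\Gamma$ if, near $q$, it is a sum of two currents with disjoint supports and positive degrees. Both summands are then minimizing, satisfy \eqref{hyp}, and have degree less than $Q$. A point that is regular for both is regular for $T$. By induction and a countable covering, the singular points at which $T$ splits form an $\cH^s$-null set. If $Q=1$ there are no such points.

Let $\Sigma$ be the closed set of singular points at which $T$ does not split, and suppose that $\cH^s(\Sigma)>0$. There are then $q\in\Sigma$ and $r_j\to0$ with
\begin{equation}\label{dens}
 \cH^s_\infty\bigl(\Sigma\cap\overline{B_{r_j}(q)}\bigr)\ge c\,r_j^s .
\end{equation}
Normalize at $q$, and construct the center manifold $M$. If $\supp T\subset M$ near $q$, then $T=Q\cur M$ there by the constancy theorem. In that case $M$ is minimal and $q$ is regular. So this does not happen, and Proposition~\ref{prop:freq} applies.

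\emph{An admissible sequence.} Put $\eps_j^2=\sH(r_j)$, which tends to zero. By Proposition~\ref{prop:freq} and \eqref{comp}, for each fixed $R$ and large $j$,
\[
 \int_{\pi^{-1}\cD_{Rr_j}}d^2\lesssim\sD(2Rr_j)\le C(R,T)\,\eps_j^2 .
\]
By Proposition~\ref{prop:cm}, $|\bH|^2\lesssim\ell^{4N-12}\le\ell^{n+2N}$, and this is bounded by a constant times the integral of $d^2$ over a nearby ball. Lemma~\ref{lem:basic}(b) therefore gives $d\le C(R,T)\eps_j$ over $\cD_{Rr_j}$. Lemma~\ref{lem:decay} improves this to
\begin{equation}\label{dom}
 d\le C(T)\,\eps_j(y/r_j)^n\quad\text{over }\cD_{3r_j}.
\end{equation}
Together with \eqref{Hd} and Proposition~\ref{prop:cm}(a), this shows that the magnifications of $(T,f)$ by $1/r_j$ are admissible over $\cD_2$. Let $w$ be the limit given by Proposition~\ref{prop:bdry}.

\emph{The limit is not single-valued.} The integral of $d^2$ over $\cD_{3r_j/2}$ is at least $c\,\sH(r_j)=c\,\eps_j^2$. By \eqref{dom}, the part with $y<\sigma r_j$ contributes at most $C(T)\sigma^{n+1}\eps_j^2$. Lemma~\ref{lem:blow}(b) now shows that $w\not\equiv Q\cur0$.

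By Proposition~\ref{prop:cm}(b),(c), the value of $d$ at a point of $\supp T$ over $\xi$ is at most a constant times the supremum of $\osc$ on $B(\xi,\ell(\xi))$. It is zero if $\ell(\xi)=0$. By \eqref{elly}, $\ell\to0$ uniformly on $\cD_{2r_j}$. The convergence of the supports therefore gives $|w|\lesssim\diam w$ pointwise. Hence $w$ is not $Q$ copies of a single-valued function, and Lemma~\ref{lem:linear} applies.

\emph{Persistence.} Let $q_j\in\Sigma\cap\overline{B_{r_j}(0)}$ with $q_j/r_j\to q_\infty$. Suppose that $w(q_\infty)$ has at least two distinct values. By Proposition~\ref{prop:bdry}, for large $j$ the magnified support is a union of at least two separated clusters, over a fixed neighborhood of $q_\infty$ and all the way down to $y=0$. By Lemma~\ref{lem:blow}(b), their degrees are the multiplicities of the values of $w(q_\infty)$, and so are positive. Thus $T$ splits at $q_j$, contrary to the definition of $\Sigma$.

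Consequently, every Hausdorff limit of the sets $r_j^{-1}(\Sigma\cap\overline{B_{r_j}(0)})$ lies in the set $Z$ of Lemma~\ref{lem:linear}. The content $\cH^s_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets. So \eqref{dens} gives $\cH^s(Z)>0$, which contradicts that lemma.
\end{proof}

\subsection{Finiteness in dimension two}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Let $\Gamma$ be the union of the curves, and choose a half-space model in which it is bounded. By Theorem~\ref{thm:main}, every point of $\Gamma$ is regular. Since $\Gamma$ is compact, $\supp T\cap\{y<y_0\}$ is a smooth embedded surface for some $y_0>0$. Send each of its points to the nearest point of $\Gamma$, together with its height. For small $y_0$ this is a proper local diffeomorphism to $\Gamma\times(0,y_0)$. It is thus a finite covering of the components that it meets, so the surface is a finite union of annuli.

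The rest of $\supp T$ is compact in $\Hyp$. By the theorem of Chang \cite{Ch}, proved in full in \cite{DSS}, interior singular points are isolated, and near each of them $T$ is a finite sum of branched minimal disks. There are therefore finitely many singular points. The normalization of $\supp T$ is a compact surface with finitely many annular ends attached.
\end{proof}

\section{Sharpness of the dimension bound}\label{sec:ex}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Write $x=(\zeta,x'')\in\mathbb C\times\R^{n-3}$, and regard $\mathbb C$ as a subspace of $\R^k$. Set
\[
 w_0=\sum_{\omega^2=\zeta^3}\cur\omega,\qquad u_0=y^{n+1}w_0 .
\]
The function $w_0$ is a Dirichlet minimizer in the $\zeta$-plane \cite{Alm,Sp}. By slicing, $\tilde w_0$ is one in $\R^{2n+2}$. Throughout this proof we take $f=0$ and $a=y$.

\emph{Step 1: the currents.} Let $G_\eps$ be the graph of $\eps u_0$ over $\cD_2$. The set $K_\sigma=\{|P|\le1,\ y\ge\sigma\}$ is compact and convex in $\Hyp$. Replace the part of $G_\eps$ in $K_\sigma$ by an area minimizer with the same boundary, supported in $K_\sigma$.

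For a unit vector $b$, the function $F=b\cdot z/y-\eps y^n$ is nonpositive on this boundary. It also satisfies $\Delta_SF\ge nF$ for all $S$. By (F1), $|z|\le\eps y^{n+1}$ on the minimizer.

The quantity $\bE$ is twice the difference between the hyperbolic mass and the integral of the closed form $y^{-n}d\xi$. So the replacement does not increase it. This gives local mass bounds, and we may let $\sigma\to0$. We obtain a current $T_\eps$ of degree two with the following properties. It is minimizing in $O\cap\Hyp$, satisfies $|z|\le\eps y^{n+1}$ there, and equals $G_\eps$ in $\{|P|>1\}$. For every open set $U\subset\cD_2$ containing $\{|\xi|\le1,\ y>0\}$,
\begin{equation}\label{exen}
 \bE(T_\eps,U)\le\eps^2\int_Uy^{-n}|Du_0|^2d\xi+O(\eps^4).
\end{equation}
In particular, \eqref{hyp} holds.

\emph{Step 2: their limit.} As $\eps\to0$, the currents $T_\eps$ are admissible over $\cD_R$ for every $R<1$. Let $w$ be a subsequential limit on $\cD_1$. Extend it by $w_0$, and put $u=y^{n+1}w$.

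For Lipschitz $\Psi$, evaluate the slices of $T_\eps$ on $\Psi(z/\eps)$. The resulting functions converge in $L^1_{\rm loc}(\cD_2)$ to $\sum_i\Psi(u_i)$. By \eqref{BV} and \eqref{exen}, their gradients have mass $O(|V|^{1/2}+\eps)$ on open sets $V$ in a fixed compact subset of $\cD_2$. Thus $\sum_i\Psi(u_i)$ has no jump across $\{|\xi|=1\}$. Since $\Psi$ is arbitrary, the two traces of $u$ agree, and $u\in W^{1,2}_{\rm loc}(\cD_2)$.

By Lemma~\ref{lem:blow}(c), \eqref{exen} and \eqref{lift}, the energy of $\tilde w$ in the unit ball is at most that of $\tilde w_0$. So $\tilde w$ is a minimizer in $B_2$ which equals $\tilde w_0$ outside $B_1$. By (F2), $w=w_0$.

\emph{Step 3: monodromy.} By Proposition~\ref{prop:bdry}, we can fix $\eps$ so small that the following holds. At every point of $\supp T_\eps$ over
\[
 \{|\zeta|=\tfrac14,\ |x''|\le\tfrac14,\ 0<y\le\tfrac14\},
\]
the vector $z/(\eps y^{n+1})$ is within $1/100$ of a square root of $\zeta^3$. The two roots are at distance $1/4$ from each other, and they are exchanged along the circle. Hence $\supp T_\eps$ has no continuous section over any of the circles $\{|\zeta|=\frac14\}\times\{(x'',y)\}$.

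Suppose that, for some $|x''|\le\frac14$, the closed disk $\{|\zeta|\le\frac14\}\times\{x''\}\subset\Gamma$ consists of regular points. For small $y$, the projection $\pi$ is then a covering map from $\supp T_\eps$ over the parallel disk at height $y$. It has a continuous section, which is a contradiction. Thus $\Sing T_\eps$ projects onto a set containing $\{|x''|\le\frac14\}\subset\R^{n-3}$, and $\cH^{n-3}(\Sing T_\eps)>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} S. Alexakis and R. Mazzeo, \emph{Renormalized area and properly embedded minimal surfaces in hyperbolic 3-manifolds}, Comm. Math. Phys. 297 (2010).

\bibitem{Alm} F. J. Almgren, Jr., \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem{An} M. T. Anderson, \emph{Complete minimal varieties in hyperbolic space}, Invent. Math. 69 (1982).

\bibitem{BD} C. Brena and S. Decio, \emph{Unique continuation for area minimizing currents}, arXiv:2406.07600.

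\bibitem{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary varifolds}, arXiv:2503.00649.

\bibitem{Ch} S. X. Chang, \emph{Two-dimensional area minimizing integral currents are classical minimal surfaces}, J. Amer. Math. Soc. 1 (1988).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, preprint, 2023.

\bibitem{DNS} C. De Lellis, S. Nardulli and S. Steinbr\"uchel, \emph{An Allard-type boundary regularity theorem for $2d$ minimizing currents at smooth curves with arbitrary multiplicity}, arXiv:2111.02991.

\bibitem{DS0} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).

\bibitem{DS1} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014); arXiv:1306.1195.

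\bibitem{DS2} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents II: center manifold} and \emph{III: blow-up}, Ann. of Math. 183 (2016).

\bibitem{DSS} C. De Lellis, E. Spadaro and L. Spolaor, \emph{Regularity theory for 2-dimensional almost minimal currents III: blowup}, J. Differential Geom. 116 (2020).

\bibitem{Fl} I. Fleschler, \emph{Allard-type regularity theory for area minimizing currents at boundaries with arbitrary multiplicity}, arXiv:2409.00820.

\bibitem{FR} I. Fleschler and R. Resende, \emph{On the regularity of area minimizing currents at boundaries with arbitrary multiplicity}, arXiv:2410.04566.

\bibitem{HJ} Q. Han and X. Jiang, \emph{Boundary regularity of minimal graphs in the hyperbolic space}, arXiv:1412.7608.

\bibitem{HL} R. Hardt and F.-H. Lin, \emph{Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space}, Invent. Math. 88 (1987).

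\bibitem{JX1} X. Jiang and J. Xie, \emph{Asymptotics of high-codimensional area-minimizing currents in hyperbolic space}, arXiv:2601.04027.

\bibitem{JX2} X. Jiang and J. Xie, \emph{Mass bounds for confined area-minimizing minimal surfaces}, arXiv:2609.01324.

\bibitem{KW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area minimizing currents, Part I}, preprint, 2023.

\bibitem{Lin1} F.-H. Lin, \emph{Asymptotic behavior of area-minimizing currents in hyperbolic space}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{Lin2} F.-H. Lin, \emph{On the Dirichlet problem for minimal graphs in hyperbolic space}, Invent. Math. 96 (1989).

\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{Sp} E. Spadaro, \emph{Complex varieties and higher integrability of Dir-minimizing $Q$-valued functions}, Manuscripta Math. 132 (2010).

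\bibitem{Wh} B. White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016).

\end{thebibliography}

\end{document}
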